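\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{defn}{Definition}
\newtheorem{remark}{Remark}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Norm}{Norm}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\cn}{cn}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}
\newcommand{\eps}{\varepsilon}
\newcommand{\C}{\mathbb C}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\smat}[1]{\left(\begin{smallmatrix}#1\end{smallmatrix}\right)}

\begin{document}

\title{Covering numbers of classical groups via the Goldberg--Shahidi Norm}
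\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $H$ be a linear, symplectic, orthogonal or unitary group of degree $n$ over an arbitrary field. The Goldberg--Shahidi Norm attaches to a conjugacy class of $H$ a congruence class of invertible matrices, and it turns products into block triangular matrices. We use this to determine covering numbers up to a bounded additive error. In a quasisplit group of large degree, a class of support $s$ has covering number $n/s+O(1)$. In any finite simple group $G$ of Lie type, a nontrivial normal subset $S$ has covering number $2\log|G|/\log|S|+O(1)$. This is the sharp form, for these groups, of a theorem of Liebeck and Shalev. The method also solves the Deligne--Simpson problem for classes of small rank in the complex symplectic and orthogonal groups.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $G$ be a group and $S$ a normal subset, that is, a union of conjugacy classes. The covering number $\cn(S)$ is the least $t$ with $S^t=G$. To find these numbers for simple groups is a basic problem of the subject \cite{AH}. For reflections and transvections, precise results go back to Scherk \cite{Scherk} and Dieudonn\'e \cite{Dieu}. For a general class, the known results give the order of magnitude. Liebeck and Shalev \cite[Theorem 1.1]{LS} proved that there is an absolute constant $c$ with
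\begin{equation}\label{LSbound}
\cn(S)\le c\,\frac{\log|G|}{\log|S|}
\end{equation}
for every nonabelian finite simple group $G$ and every normal subset $S\not\subseteq\{1\}$. In this paper we determine covering numbers in the classical groups up to an \emph{additive} constant, over any field.

Let $F$ be a field of any characteristic. Let $H$ be $\GL_n(F)$, or the isometry group of a nondegenerate alternating, quadratic or Hermitian form on a space $X$ of dimension $n$. Write $w$ for the Witt index, with $w=\lfloor n/2\rfloor$ for $\GL_n$. Write $\Omega$ for the subgroup $\SL_n$, $\Sp_n$, $\Omega_n$ or $\mathrm{SU}_n$ of $H$. The \emph{rank} and the \emph{support} of $g\in H$ are
\[
\rk g=\rank(g-1),\qquad \supp g=\min_{\lambda\in\overline F}\rank(g-\lambda).
\]

Our tool comes from the theory of intertwining operators. Enlarge $X$ by $k$ hyperbolic planes, and let $N$ be the unipotent radical of the parabolic subgroup with Levi factor $\GL_k\times H$. Its elements are pairs of matrices $(\xi,\eta)$, with $\eta$ of size $k\times k$. Shahidi \cite{Sha} and Goldberg--Shahidi \cite{GS} defined a map $\Norm$ to $H$ on the set where $\eta$ is invertible. Mitra and Spallone \cite{MS} studied it for $k\le n$, when its image lies among the elements of rank at most $k$. They used it to match the conjugacy classes of such elements with twisted conjugacy classes in $\GL_k$, and so obtained an integration formula for $N$.

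We use this matching to multiply conjugacy classes. If $\eta$ is block triangular, then $\Norm(\xi,\eta)$ is the product of the Norms of the diagonal blocks. So to write $h$ as a product of elements from given classes, it is enough to bring its $\eta$ to block triangular form with given diagonal blocks. We show that the blocks can be prescribed one after another, with no loss at each step, once $\eta$ has a suitable isotropic subspace. This gives our result:

\begin{thm}\label{main}
There is an absolute constant $K$ with the following property. Let $s\ge1$ and suppose that $w\ge Ks$. Let $C_1,\dots,C_t$ be conjugacy classes of $H$ of ranks $s_i\le s$, and put $k=s_1+\dots+s_t$. Let $\mathcal C$ be the coset of $\Omega$ containing their product. Then
\[
\{h\in\mathcal C\mid \rk h\le k-Ks\}\ \subseteq\ C_1\cdots C_t\ \subseteq\ \{h\in\mathcal C\mid \rk h\le k\}.
\]
\end{thm}

Both the error term and a hypothesis on $w$ are needed; see Section \ref{examples}. The next theorem applies to classes of any size. Its hypothesis $n\le 2w+4$ holds for all quasisplit groups, and for all forms over finite, $p$-adic or algebraically closed fields.

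\begin{thm}\label{cover}
There is an absolute constant $K$ such that, if $K\le n\le 2w+4$, then every conjugacy class $C$ of $\Omega$ of support $s\ge 1$ satisfies
\[
\frac{n-6}{s}\ \le\ \cn(C)\ \le\ \frac ns+K .
\]
\end{thm}

For finite groups this identifies the constant in (\ref{LSbound}).

\begin{thm}\label{finite}
There is an absolute constant $K$ such that, for every finite simple group $G$ of Lie type and every normal subset $S\not\subseteq\{1\}$,
\[
\left|\,\cn(S)-2\,\frac{\log|G|}{\log|S|}\,\right|\le K .
\]
\end{thm}

In Section \ref{DSsection} we apply the method to the Deligne--Simpson problem. This asks for which classes $C_1,\dots,C_t$ there are $g_i\in C_i$ with $g_1\cdots g_t=1$ that generate an irreducible group. For $\GL_n(\C)$ it has been solved; see \cite{Simpson,Kostov,CBS,CBH,Shu}. For the other classical groups we know of no general solution. We give an exact answer for classes of small rank, and make no claim about other classes.

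\begin{thm}\label{DS}
There is an absolute constant $K$ with the following property. Let $H$ be $\Sp_n(\C)$ or $\mathrm O_n(\C)$. Let $C_1,\dots,C_t$ be conjugacy classes of ranks $1\le s_i\le n/K$, and put $k=\sum s_i$. Then the Deligne--Simpson problem for these classes has a solution if and only if $k\ge 2n$ and, in the orthogonal case, $k$ is even.
\end{thm}

The closest earlier results, besides (\ref{LSbound}), are these. Lawther and Liebeck \cite{LL}, and Ellers, Gordeev and Herzog \cite{EGH}, gave bounds that are linear in the Lie rank. Lev \cite{Lev} showed that the largest covering number of a class in $\mathrm{PSL}_n(F)$ is $n$, when $n\ge3$ and $|F|\ge4$. Liebeck and Simion \cite{LSi} proved $\cn(C)\le120\dim G/\dim C$ for simple algebraic groups, and Mar\'oti and Pyber \cite{MP} extended (\ref{LSbound}) to products of different normal sets. The character bounds of \cite{BLST,LT} add equidistribution statements over finite fields. For a general class, the bounds in all these works lose at least a constant factor. Our additive constants are effective but large, and we have not tried to optimize them.

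Several ingredients are not ours. On elements of rank exactly $k$, the Norm is inverse to Wall's parametrization of isometries \cite{Wall}. The link between triangular bases and factorizations is developed in \cite{Wall,BW,McP}. Thus Section \ref{normsection} is known; we include proofs to cover all types and characteristics at once. Prescribing $1\times1$ pivots one at a time is the method of Sourour \cite{Sourour} and of Ellers and Gordeev \cite{EG}. The matrix manipulations of Section \ref{large} are in the tradition of \cite{DV,LS,Nikolov}. The new step is Proposition \ref{peel}, which prescribes a block of any size and can be repeated.

The paper is arranged as follows. Section \ref{prelim} fixes notation and recalls Witt's theorem. Section \ref{normsection} sets up the Norm map. In Section \ref{leversection} we prescribe diagonal blocks. This leaves a remainder of rank $O(s)$, which is handled by the bound for classes of large support in Section \ref{large}. In Section \ref{final} we prove Theorems \ref{main}, \ref{cover} and \ref{finite} and give two examples. Section \ref{DSsection} contains a density argument and the proof of Theorem \ref{DS}.

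\section{Preliminaries}\label{prelim}

\subsection{Notation}
We treat the four types together. Each is given by an $F$-algebra $E$ with involution, a sign $\eps$, and an additive group $\Lambda_k$ of $k\times k$ matrices over $E$.
\begin{center}
\begin{tabular}{llcl}
type & $E$ & $\eps$ & $\Lambda_k$\\ \hline
linear & $F\times F$, factors exchanged & $1$ & skew-Hermitian matrices\\
unitary & a separable quadratic extension & $1$ & skew-Hermitian matrices\\
orthogonal & $F$ & $1$ & alternating matrices\\
symplectic & $F$ & $-1$ & symmetric matrices
\end{tabular}
\end{center}
Write $c^*$ for the conjugate transpose of a matrix $c$, and $\equiv$ for congruence modulo $\Lambda_k$. In all cases $c\equiv\eps c^*$ for square $c$. If $z\in\Lambda_k$, then $z^*=-\eps z$, and $c^*zc\in\Lambda_l$ for every $k\times l$ matrix $c$. Diagonal blocks of an element of $\Lambda_k$ lie in the corresponding groups $\Lambda_l$.

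Let $X=E^n$, and fix an $n\times n$ matrix $\beta$ such that $J=\beta+\eps\beta^*$ is invertible. For matrices $x,x'$ with columns in $X$, put
\[
\la x,x'\ra=x^*Jx',\qquad Q(x)=x^*\beta x \bmod\Lambda .
\]
Then $Q(x+x')\equiv Q(x)+Q(x')+\la x,x'\ra$, and
\[
H=\{h\in\GL_n(E)\mid h^*\beta h\equiv\beta\}.
\]
In the linear type we take $\beta=(1,0)$, so that $H=\{(g,{}^tg^{-1})\}\cong\GL_n(F)$. The two components of an element of $H$ have the same rank and the same support. In this type, a subspace means a free submodule, and linear algebra is done in each component separately.

The group $\Omega$ is the kernel of the determinant in the linear and unitary types. It is $H$ in the symplectic type. In the orthogonal type it is the joint kernel of the Dickson invariant and the spinor norm. So $H/\Omega$ is abelian.

For a nondegenerate subspace $Y$, let $H_Y$ be the group of elements of $H$ that are trivial on $Y^\perp$. These are the elements $h$ with $(1-h)X\subseteq Y$. The group $\Omega_Y=\Omega\cap H_Y$ is the group ``$\Omega$'' of the space $Y$. If $Y$ is a hyperbolic plane, then $H=H_Y\Omega$. For these standard facts see \cite{HO}.

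\begin{lemma}\label{support}
\begin{enumerate}
\item $\rk$ and $\supp$ are subadditive on products.
\item If $\rk g\le n/2$, then $\supp g=\rk g$.
\item If $\supp g=s<n/2$, then $g=\lambda g_0$ with $\lambda$ a scalar in $H$ and $\rk g_0=s$.
\end{enumerate}
\end{lemma}
\begin{proof}
The first two statements are immediate. For the third, an eigenvalue $\lambda$ with more than $n/2$ Jordan blocks has a minimal polynomial of degree one. If $g$ preserves a form, then $\bar\lambda^{-1}$ has as many Jordan blocks as $\lambda$, and so $\lambda\bar\lambda=1$.
\end{proof}

\subsection{Frames}
A \emph{frame of size $a$} is an injective $n\times a$ matrix. It is \emph{singular} if $Q(x)=0$. A frame $(e,f)$ is \emph{hyperbolic} if $e$ and $f$ are singular and $\la e,f\ra=1$; its span is a hyperbolic subspace. The largest size of a singular frame is $w$.

Witt's theorem says that two frames with the same size and the same value of $Q$ lie in one $H$-orbit. (In the linear type it says that two surjections $F^n\to F^a$ which agree on a subspace differ by an automorphism fixing that subspace pointwise.) In particular every singular frame extends to one of size $w$, and the orthogonal complement of a hyperbolic subspace of dimension $2a$ has Witt index $w-a$.

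\begin{lemma}\label{frames}
Let $a\le w$, and let $Y$ be a hyperbolic subspace of dimension $2a$.
\begin{enumerate}
\item Every $a\times a$ matrix is the value of $Q$ on some frame in $Y$.
\item Any $a$ vectors of $X$ are carried into $Y$ by some element of $H$. In particular they lie in a hyperbolic subspace of dimension $2a$.
\item If $a<w$, then the element in {\rm(2)}, and the element given by Witt's theorem for frames of size $a$, may be taken in $\Omega$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $(e,f)$ is a hyperbolic basis of $Y$, then $e+fc$ is a frame with $Q(e+fc)\equiv c$. Any $a$ vectors lie in the span of a frame of size $a$, so (2) follows from (1) and Witt's theorem. If $a<w$, then by (2) such a frame is orthogonal to a hyperbolic plane. Its stabilizer therefore maps onto $H/\Omega$, which gives (3).
\end{proof}

\section{The Goldberg--Shahidi Norm}\label{normsection}

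\subsection{The unipotent radical}
Let $N_k$ be the set of pairs $(\xi,\eta)$, with $\xi$ an $n\times k$ matrix and $\eta$ a $k\times k$ matrix, such that $\eta\equiv\xi^*\beta\xi$. Such a pair satisfies
\begin{equation}\label{relation}
\eta+\eps\eta^*=\xi^*J\xi .
\end{equation}
Up to signs and a transpose, these are the coordinates on the unipotent radical used in \cite[Section 3]{MS}.

\begin{defn}
For $(\xi,\eta)\in N_k$ with $\eta$ invertible, put
\[
\Norm(\xi,\eta)=1-\xi\eta^{-1}\xi^*J .
\]
\end{defn}

Let $\xi,\eta,y$ be any matrices with $\xi^*J=\eta y$. Then $\beta\xi y+y^*\xi^*\beta\equiv y^*\xi^*J=y^*\eta y$, and so
\begin{equation}\label{isometry}
(1-\xi y)^*\beta(1-\xi y)-\beta\equiv y^*(\xi^*\beta\xi-\eta)y .
\end{equation}
Taking $y=\eta^{-1}\xi^*J$ shows that $\Norm$ takes values in $H$. For $a\in\GL_k(E)$ and $h\in H$ we have
\begin{equation}\label{equiv}
\Norm(h\xi a,a^*\eta a)=h\Norm(\xi,\eta)h^{-1}.
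\end{equation}
We call $\eta$ and $a^*\eta a$ \emph{congruent}. If $\xi$ is a frame, then $1-\Norm(\xi,\eta)$ has the same image as $\xi$.

\subsection{Wall forms}

\begin{prop}\label{wall}
Let $g\in H$ have rank $k$, and let $\xi$ be a frame spanning $(1-g)X$. Then $g=\Norm(\xi,\eta)$ for a unique $\eta$. Two elements with congruent matrices $\eta$ are conjugate under $H$, and under $\Omega$ if $k<w$.
\end{prop}
\begin{proof}
Write $1-g=\xi y$ with $y:X\to E^k$ surjective. Since $g$ is an isometry, $\ker(1-g)$ is the orthogonal complement of $(1-g)X$. So $y$ and $\xi^*J$ have the same kernel, and $\xi^*J=\eta y$ for a unique invertible $\eta$. As $y$ has a right inverse, (\ref{isometry}) gives $\eta\equiv\xi^*\beta\xi$. The last statement follows from (\ref{equiv}), Witt's theorem and Lemma \ref{frames}(3).
\end{proof}

We call $\eta$ the \emph{Wall form} of $g$; it is well defined up to congruence. By Lemma \ref{frames}(1), every invertible $k\times k$ matrix is the Wall form of an element of $H_Y$, whenever $Y$ is hyperbolic of dimension at least $2k$.

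\subsection{Products}

\begin{defn}
An invertible matrix $\eta$ \emph{factors as} $(\eta_1,\dots,\eta_t)$ if it is congruent to a block upper triangular matrix with diagonal blocks $\eta_1,\dots,\eta_t$.
\end{defn}

\begin{prop}\label{product}
If the Wall form of $h$ factors as $(\eta_1,\dots,\eta_t)$, then $h=g_1\cdots g_t$, where $g_i\in H$ has Wall form $\eta_i$.
\end{prop}
\begin{proof}
By induction we may take $t=2$. By (\ref{equiv}) we may suppose that $h=\Norm(\xi,\eta)$, with $\xi=(\xi_1,\xi_2)$ a frame and $\eta=\smat{\eta_1&\eta_{12}\\0&\eta_2}$. Then $(\xi_i,\eta_i)$ lies in the appropriate $N_{k_i}$, and $\eta_{12}=\xi_1^*J\xi_2$ by (\ref{relation}). Inverting $\eta$ gives
\[
h=1-\xi_1\eta_1^{-1}\xi_1^*J-\xi_2\eta_2^{-1}\xi_2^*J+\xi_1\eta_1^{-1}\xi_1^*J\,\xi_2\eta_2^{-1}\xi_2^*J=\Norm(\xi_1,\eta_1)\Norm(\xi_2,\eta_2).
\]
Each $\xi_i$ is a frame, so the factors have the stated Wall forms.
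\end{proof}

\begin{remark}\label{merge}
Let $\eta_1,\dots,\eta_t$ have sizes at most $s$ and total size at least $s$. We can cut the list into consecutive groups, each of total size between $s$ and $3s$, and replace each group by its block diagonal sum. We call this \emph{merging}. If $3s\le w$, then by Proposition \ref{product} the class attached to a merged block lies in the product of the classes attached to its members.
\end{remark}

\section{Prescribing the diagonal blocks}\label{leversection}

For $\eta\in\GL_r(E)$ we write $\eta(u,v)=u^*\eta v$.

\begin{defn}
A \emph{lever of size $\ell$} for $\eta$ is an $r\times\ell$ matrix $p$ such that $\eta(p,p)=0$ and the $r\times2\ell$ matrix $(\eta p,\eta^*p)$ is injective.
\end{defn}

A lever lets us split off any block of size at most $\ell$, and it survives in the complement.

\begin{prop}\label{peel}
Suppose that $\eta\in\GL_r(E)$ has a lever of size $\ell$, and that $r\ge4\ell$. Let $\eta_1\in\GL_s(E)$ be arbitrary, with $s\le\ell$. Then $\eta$ factors as $(\eta_1,\eta_2)$, where $\eta_2\in\GL_{r-s}(E)$ again has a lever of size $\ell$.
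\end{prop}
\begin{proof}
Let $p$ be the lever, and put $p'=\eta^{-1}\eta^*p$. Then the matrix $(p,p')$ is injective. Define
\[
P=\{v\in E^r\mid\eta(p,v)=0\},\qquad P_0=\{v\in P\mid\eta(v,p)=0\},
\]
and let $P_1$ be the span of $(p,p')$. We have $P_1\subseteq P$, since $\eta(p,p')=\eta(p,p)^*=0$. The space $P$ has dimension $r-\ell$. In it, $P_0$ has codimension $\ell$, because $p$ is a lever, and $P_1$ has codimension $r-3\ell$. Both codimensions are at least $s$.

No vector space is a union of two proper subspaces. Choosing columns one at a time, we therefore find an injective $r\times s$ matrix $b$ with columns in $P$, whose span meets both $P_0$ and $P_1$ trivially. The first condition says that $\eta(b,p)^*$ is injective. Hence $\eta(b,p):E^\ell\to E^s$ is surjective.

Since $\eta(p,b)=0$ and $\eta(p,p)=0$, for every $\ell\times s$ matrix $c$ we have
\[
\eta(b+pc,\,b+pc)=\eta(b,b)+\eta(b,p)\,c .
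\]
So we can choose $c$ such that $b'=b+pc$ satisfies $\eta(b',b')=\eta_1$. The columns of $b'$ lie in $P$, and $(p,p',b')$ is injective.

Let $W_2=\{v\mid\eta(v,b')=0\}$, and let $\eta_2$ be the restriction of $\eta$ to $W_2$. As $\eta_1$ is invertible, $E^r=b'E^s\oplus W_2$, and this decomposition shows that $\eta$ factors as $(\eta_1,\eta_2)$.

The columns of $p$ lie in $W_2$. To see that $p$ is a lever for $\eta_2$, suppose that $c_1,c_2\in E^\ell$ satisfy
\[
v^*(\eta pc_1+\eta^*pc_2)=0\qquad\text{for all }v\in W_2 .
\]
This says that $\eta(W_2,\,pc_1+p'c_2)=0$. Since $\eta$ is nondegenerate, $pc_1+p'c_2$ lies in $b'E^s$. As $(p,p',b')$ is injective, $c_1=c_2=0$.
\end{proof}

Any element acquires a lever after a change of small rank.

\begin{prop}\label{lever}
Let $h\in H$ and $4\ell\le w$. There is $y\in H$ with $\rk y\le8\ell$ such that the Wall form of $hy$ has a lever of size $\ell$.
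\end{prop}
\begin{proof}
Choose a singular frame $(x,x',x'')$ with each part of size $\ell$. The singular frames $(x,x')$ and $h^{-1}(x',x'')$ lie in a hyperbolic subspace $Y$ of dimension $8\ell$, by Lemma \ref{frames}(2). By Witt's theorem some $y\in H_Y$ carries the first to the second. Then $h'=hy$ satisfies $h'x=x'$ and $h'x'=x''$.

Write $h'=\Norm(\xi,\eta)$ with $\xi$ a frame, and put $p=\eta^{-1}\xi^*Jx$. Then $\xi p=x-x'$, so
\[
\eta(p,p)=\la x-x',x\ra=0 .
\]
We have $\eta p=\xi^*Jx$, and (\ref{relation}) gives $\eps\eta^*p=\xi^*J\xi p-\eta p=-\xi^*Jx'$. Finally $\xi^*J(x,x')$ is injective, because its product with $\xi\eta^{-1}$ is $(x-x',x'-x'')$.
\end{proof}

\section{Classes of large support}\label{large}

In this section a \emph{class} is an orbit of $\Omega$ acting on $H$ by conjugation. We prove a bound that is crude, but is uniform in the field and is bounded when the support is proportional to $n$.

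\begin{prop}\label{bounded}
There is an absolute constant $c_0$ with the following property. Suppose that $n\le2w+4$. Let $C_1,\dots,C_t$ be classes of support at least $\sigma$, where $\sigma\ge100$. If $t\ge c_0(n/\sigma)^2$, then $C_1\cdots C_t$ is a coset of $\Omega$.
\end{prop}

We first write $\Omega$ as a product of a fixed sequence of conjugate unipotent subgroups. We then show that a product of two classes contains a coset of each of them.

\subsection{Unipotent subgroups}
For a singular frame $x$ of size $b$ and $z\in\Lambda_b$, put
\[
u(x,z)=1+xzx^*J .
\]
This lies in $\Omega$ and is additive in $z$. Let $U(x)$ be the group of these elements. For $h\in H$ we have $hu(x,z)h^{-1}=u(hx,z)$.

\begin{lemma}\label{SL}
Let $L$ be a field and $j\ge3$. Then $\SL_{2j}(L)$ is an alternating product, of absolutely bounded length, of the groups $\smat{1&*\\0&1}$ and $\smat{1&0\\ *&1}$, where the blocks have size $j$.
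\end{lemma}
\begin{proof}
Given $\smat{A&B\\C&D}\in\SL_{2j}(L)$, the map $C$ is injective on $\ker A$, so $A+ZC$ is invertible for some $Z$. Three block operations thus reduce the matrix to
\[
\diag(A',D')=\diag(A'D',1)\diag(D'^{-1},D').
\]
By Whitehead's identity, a matrix $\diag(T,T^{-1})$ is a product of six block elementary matrices. By a theorem of R.~C. Thompson \cite{Th}, every element of $\SL_j(L)$ with $j\ge3$ is a commutator in $\GL_j(L)$. So $A'D'=T_1T_2T_1^{-1}T_2^{-1}$, and then $\diag(A'D',1)$ is the product of the matrices $\diag(T,T^{-1})$ for $T=T_1,\ T_2,\ (T_2T_1)^{-1}$.
\end{proof}

\begin{lemma}\label{siegel}
Let $Y$ be hyperbolic of dimension $2m$, with $m\ge6$ even. Then $\Omega_Y$ is a product of an absolutely bounded number of groups $U(x)$, with $x$ a singular frame of size $m$ in $Y$.
\end{lemma}
\begin{proof}
Let $(e,f)$ be a hyperbolic basis of $Y$. In the linear type, $U(e)$ and $U(f)$ are the two groups of Lemma \ref{SL} in $\SL_{2m}(F)$, and we are done. So suppose that $E$ is a field.

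For $A\in\GL_m(E)$ define $\mu(A)\in H_Y$ by $e\mapsto eA$ and $f\mapsto f(A^*)^{-1}$. Cut $e=(e',e'')$ and $f=(f',f'')$ into halves. Then $\mu$ carries the two groups of Lemma \ref{SL} into $U((e',f''))$ and $U((e'',f'))$. So $\mu(\SL_m(E))$ lies in a product of the required kind.

Let $h\in\Omega_Y$ and write $he=eA+fC$. Then $A^*C\in\Lambda_m$. We claim that $A+zC$ is invertible for some $z\in\Lambda_m$. Multiplying $h$ on both sides by elements $\mu(B)$, we may suppose that $C=\diag(1_j,0)$. Then $A=\smat{A_1&0\\A_3&A_4}$, with $A_1\in\Lambda_j$ and $A_4$ invertible. In the orthogonal type $j$ is even, since its parity is the Dickson invariant. So in each type $\Lambda_j$ contains an invertible matrix $z_1$, and $z=\diag(z_1-A_1,0)$ proves the claim.

Now $u(e,z)he=eA'+fC$ with $A'$ invertible, and $CA'^{-1}\in\Lambda_m$. An element of $U(f)$ carries this frame to $eA'$. The stabilizer of $e$ in $H_Y$ is $U(e)$. Hence
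\[
h\in U(e)\,U(f)\,\mu(A')\,U(e),\qquad \mu(A')\in\Omega_Y .
\]

It remains to correct the determinant of $A'$. Put $i=2$ in the orthogonal type and $i=1$ otherwise. Since $\mu(A')\in\Omega_Y$, we have $\det A'=d^i$ for some $d\in F^\times$. Take an invertible $z_0\in\Lambda_i$, and let $e_0,f_0$ be the first $i$ columns of $e,f$. In the basis $(e_0z_0,f_0)$, the groups $u(e_0,Fz_0)$ and $u(f_0,Fz_0^{-1})$ act as the two root subgroups of $\SL_2(F)\otimes1_i$. So $\mu(\diag(d\,1_i,1))$ lies in $(U(e)U(f))^3$. It differs from $\mu(A')$ by an element of $\mu(\SL_m(E))$.
\end{proof}

\subsection{A product decomposition of $\Omega$}
For the rest of this section, suppose that $n\le2w+4$, and fix an integer $a\ge1$ with $100a\le n$. Thus $w\ge48a$.

\begin{defn}
For a singular frame $(x,x')$, with $x$ and $x'$ of size $2a$, put
\[
V(x,x')=\{u(x,z)\,u(x',-z)\mid z\in\Lambda_{2a}\}.
\]
We call these groups \emph{basic}.
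\end{defn}

By Lemma \ref{frames}(3), the basic groups form a single conjugacy class under $\Omega$.

\begin{lemma}\label{basic}
There is a sequence $V_1,\dots,V_M$ of basic groups with $M=O((n/a)^2)$ and $\Omega=V_1\cdots V_M$.
\end{lemma}
\begin{proof}
Let $(x_1,\dots,x_5)$ be a singular frame with each part of size $a$. For $c\in M_a(E)$ put
\[
r(x_i,x_j;c)=1+(x_icx_j^*-\eps x_jc^*x_i^*)J .
\]
The basic groups of the frames $(x_1+x_5,x_2,x_3,x_4)$ and $(x_1,x_2,x_3,x_4)$ lie in the abelian group $U((x_1,\dots,x_5))$. Their product contains
\[
u((x_1+x_5,x_2),z)\,u((x_1,x_2),-z)\qquad(z\in\Lambda_{2a}).
\]
For $z=\smat{0&c\\-\eps c^*&0}$ this is $r(x_5,x_2;c)$. For $z=\diag(z_0,0)$ it is $u(x_5,z_0)\,r(x_1,x_5;z_0)$. Any singular frame of size $2a$ can serve as $(x_5,x_2)$. So every group $r(x,x';M_a(E))$ lies in a product of two basic groups, and every $U(x)$ with $x$ of size $a$ lies in a product of four. Cutting $\Lambda_{ja}$ into blocks, we see that $U(x)$ lies in a product of $O(j^2)$ basic groups when $x$ has size $ja$.

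Let $m$ be the largest multiple of $2a$ with $m\le w$. By Lemma \ref{siegel}, $\Omega_Y$ lies in a product of $O((n/a)^2)$ basic groups for each hyperbolic $Y$ of dimension $2m$. It now suffices to write $\Omega$ as a product of three such groups.

Fix such a subspace $Y_0$, and let $v_0$ be a basis of $Y_0^\perp$. Its size is $d=n-2m<8a$, so $3d<m$. Inside $Y_0$ choose three mutually orthogonal hyperbolic subspaces of dimension $2d$. In the first two choose frames $v_1,v_2$ with $Q(v_i)=Q(v_0)$, and call the third $Z$. By Witt's theorem $Y_i=v_i^\perp$ is isometric to $Y_0$.

Let $h\in\Omega$. By Lemma \ref{frames}, some $h_1\in\Omega_{Y_1}$ carries the $Y_1$-component of $hv_0$ into $Z$. Then $h_1hv_0$ and $v_0$ are frames in $Y_2$ with the same value of $Q$. So $h_2h_1hv_0=v_0$ for some $h_2\in\Omega_{Y_2}$, and $h_2h_1h\in\Omega_{Y_0}$. Thus $\Omega=\Omega_{Y_1}\Omega_{Y_2}\Omega_{Y_0}$.
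\end{proof}

\subsection{Products of two classes}

\begin{lemma}\label{move}
If $\supp g\ge16a$, then there is a singular frame $x$ of size $2a$ such that $(x,gx)$ is a frame.
\end{lemma}
\begin{proof}
Suppose that we have such an $x$ of size $j<2a$. Let $Y$ be a hyperbolic subspace of dimension $4j$ containing $(x,gx)$. The Witt index of $Y^\perp$ is at least $3$. For $v\in Y^\perp$, let $\bar gv$ be the $Y^\perp$-component of $gv$. If some singular $v\in Y^\perp$ makes $(v,\bar gv)$ a frame, then we can add $v$ to $x$. So suppose that there is no such $v$.

Let $E$ be a field. Then every singular vector of $Y^\perp$ is an eigenvector of $\bar g$. Two orthogonal singular vectors span a singular subspace, so they have the same eigenvalue. Any two singular vectors are orthogonal to a common nonzero singular vector, and the singular vectors span $Y^\perp$. Hence $\bar g$ is a scalar.

In the linear type write $\bar g=(\bar g_1,\bar g_2)$. Either $\bar g_1$ is a scalar, or some $v_1$ is not an eigenvector of it. In the latter case every nonzero $v_2$ in the hyperplane orthogonal to $v_1$ is an eigenvector of $\bar g_2$, so $\bar g_2$ is a scalar on that hyperplane.

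In all cases $\supp g\le2\dim Y+1=8j+1<16a$, a contradiction.
\end{proof}

\begin{lemma}\label{coset}
Let $C,C'$ be classes of support at least $16a$. Then $CC'$ contains a coset $Vy$ of every basic group $V$.
\end{lemma}
\begin{proof}
Take $g\in C$ and $g'\in C'$, with frames $e$ and $e'$ as in Lemma \ref{move}. By Lemma \ref{frames}(1) there is a frame $(x,x',x'')$, with each part singular of size $2a$, such that
\[
\la x,x'\ra=\la e',g'e'\ra,\qquad\la x',x''\ra=\la e,ge\ra,\qquad\la x,x''\ra=0 .
\]
After conjugating $g$ and $g'$ by elements of $\Omega$, we have $g'x=x'$ and $gx'=x''$. So $y=gg'$ carries $x$ to $x''$, and $(x,x'')$ is a singular frame. For $z\in\Lambda_{2a}$,
\[
u(x,z)\,y\,u(x,z)^{-1}=u(x,z)\,u(x'',-z)\,y .
\]
Thus $CC'\supseteq V(x,x'')y$. The general case follows by conjugation.
\end{proof}

\begin{proof}[Proof of Proposition \ref{bounded}]
Take $a=\lfloor\sigma/100\rfloor$, and let $V_1,\dots,V_M$ be as in Lemma \ref{basic}. Then $M=O((n/\sigma)^2)$. By Lemma \ref{coset} we may choose $y_1,\dots,y_M$ successively so that
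\[
C_{2j-1}C_{2j}\supseteq(y_1\cdots y_{j-1})^{-1}\,V_j\,(y_1\cdots y_{j-1})\cdot y_j .
\]
Multiplying these gives
\[
C_1\cdots C_{2M}\supseteq V_1\cdots V_M\,y_1\cdots y_M=\Omega\,y_1\cdots y_M .
\]
A product of classes lies in a single coset of $\Omega$. So equality holds, and further factors only change the coset.
\end{proof}

\section{Final covering theorems}\label{final}

\subsection{Products of classes of small rank}

\begin{proof}[Proof of Theorem \ref{main}]
The second inclusion is Lemma \ref{support}(1). For the first, we may suppose that $s\ge100$, at the cost of multiplying $K$ by $100$. We take $K=3c_0\cdot72^2+40$. Let $h\in\mathcal C$ with $\rk h\le k-Ks$. By merging (Remark \ref{merge}), we may suppose instead that $s\le s_i\le3s$ for all $i$. Let $\eta_i$ be the Wall form of $C_i$, and put $\ell=3s$.

By Proposition \ref{lever}, there is $y$ with $\rk y\le24s$ such that the Wall form $\eta$ of $hy$ has a lever of size $\ell$. The size of $\eta$ is at most $k-(K-24)s$. Apply Proposition \ref{peel} to split off $\eta_1,\eta_2,\dots$ in turn, for as long as the remaining form has size at least $4\ell$. This stops after $j$ steps, where
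\[
s_1+\dots+s_j\le k-(K-24)s .
\]
By Propositions \ref{product} and \ref{wall}, we have $hy=g_1\cdots g_jh'$, with $g_i\in C_i$ and $\rk h'<12s$. So
\[
h=g_1\cdots g_j\,h'',\qquad h''=h'y^{-1},\qquad\rk h''\le36s .
\]

By Lemma \ref{frames}(2), $h''$ lies in $H_Y$ for a hyperbolic $Y$ of dimension $72s$. The remaining classes $C_{j+1},\dots,C_t$ have total rank at least $(K-24)s$, so there are at least $c_0\cdot72^2$ of them. Each meets $H_Y$, in elements whose support on $Y$ is $s_i\ge s$ by Lemma \ref{support}(2). By Proposition \ref{bounded}, applied to $Y$, their product contains a coset of $\Omega_Y$ in $H_Y$. This coset lies in $h''\Omega$, because $h\in\mathcal C$. Since $\Omega\cap H_Y=\Omega_Y$, it contains $h''$.
\end{proof}

From now on, $K_1$ denotes the constant of Theorem \ref{main}.

\subsection{Covering numbers}

\begin{proof}[Proof of Theorem \ref{cover}]
On a hyperbolic subspace of dimension $2w$, take the element $\mu(A)$, where $A\in\SL_w(F)$ is a single unipotent Jordan block. It lies in $\Omega$, it is unipotent, and its fixed space has dimension $2+(n-2w)\le6$. So its support is at least $n-6$. Elements of $C^t$ have support at most $ts$, which gives the lower bound.

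For the upper bound, suppose first that $w\ge K_1s$. By Lemma \ref{support}(3) and Proposition \ref{wall}, we have $C=\lambda C_0$, where $\lambda$ is a scalar and $C_0$ is a conjugacy class of $H$ of rank $s$. If $t\ge n/s+K_1$, then $C_0^t$ is a coset of $\Omega$ by Theorem \ref{main}. Hence $C^t=\Omega$.

If $w<K_1s$, then $n<(2K_1+4)s$. So $s\ge100$ when $n$ is large, and $C^t=\Omega$ for all $t\ge c_0(2K_1+4)^2$ by Proposition \ref{bounded}.
\end{proof}

\subsection{Finite simple groups}

\begin{proof}[Proof of Theorem \ref{finite}]
Since $|G|\le|S|^{\cn(S)}$, we have $1\le\log|G|/\log|S|\le\cn(S)$. So there is nothing to prove where $\cn(S)$ is absolutely bounded. This is the case for groups of bounded Lie rank, by (\ref{LSbound}), since there a nontrivial class has size at least a fixed positive power of $|G|$.

We may therefore suppose that $G=\Omega/Z$, where $Z$ is the group of scalars in $\Omega$ and $n$ is large. Let $s$ be the largest support of an element of $\Omega$ lying over $S$. Support is unchanged by scalars, so the proof of Theorem \ref{cover} gives
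\[
\cn(S)=n/s+O(1).
\]
Thus we may also suppose that $s/n$ is smaller than any given absolute constant.

An element of rank $j$ is determined by a pair $(\xi,\eta)$, and there are at most $|E|^{nj+j^2}$ of these. By Lemma \ref{support}(3), $|S|\le|E|^{ns+s^2+2}$.

For a lower bound, write an element of support $s$ lying over $S$ as $\lambda g_0$, and let $\eta$ be the Wall form of $g_0$. Fix a hyperbolic frame $(e,f)$ of size $2s$. For each $n\times s$ matrix $v$ orthogonal to it, there is a frame $\xi=e+fc+v$ with $Q(\xi)\equiv\eta$. This gives at least $|E|^{(n-2s)s}$ frames. Each $\Norm(\xi,\eta)$ is conjugate to $g_0$ under $\Omega$, and determines the span of $\xi$. As $|Z|\le|E|$, we get $|S|\ge|E|^{ns-3s^2-1}$.

So, with logarithms to the base $|E|$, we have $\log|S|=ns+O(s^2)$. The order formulas give $\log|G|=n^2/2+O(n)$ in each of the four types. Therefore
\[
2\,\frac{\log|G|}{\log|S|}=\frac ns\Big(1+O\Big(\frac sn\Big)\Big)=\frac ns+O(1).\qedhere
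\]
\end{proof}

\subsection{Two examples}\label{examples}

\subsubsection{Symplectic example}
Let $H=\Sp_n(F)$, in characteristic different from $2$. Suppose that $g_1\cdots g_t=-1$, and that $-1$ is not an eigenvalue of $g_1$. Then $g_2\cdots g_t=-g_1^{-1}$ has rank $n$, so that $k\ge n+s_1$. Thus the error term $Ks$ in Theorem \ref{main} is of the right order.

\subsubsection{Orthogonal example}
Let $H$ be the compact group $\mathrm O_n(\mathbb R)$, so that $w=0$. The class of a plane rotation through a small angle $\theta$ has rank $2$. A product of $t$ such rotations moves each unit vector through an angle of at most $t\theta$, so the covering number in $\Omega$ is at least $\pi/\theta$. Thus some hypothesis on the Witt index is needed.

\section{The Deligne--Simpson problem}\label{DSsection}

In this section $F=\C$ and $H$ is symplectic or orthogonal, so that $c^*$ is the transpose of $c$.

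\subsection{A density argument}
Whether a matrix factors in a given way does not depend on $H$. We may therefore study this question in an auxiliary group of our choosing. Passing between two groups through a common $\eta$ is the device behind middle convolution; see \cite{DR}.

\begin{prop}\label{dense}
There is an absolute constant $K_2$ with the following property. Let $\eta_1,\dots,\eta_t$ be invertible complex matrices of sizes at most $s$, and of total size $k\ge K_2s$. Then the matrices that factor as $(\eta_1,\dots,\eta_t)$ contain a Zariski dense open subset of $\GL_k(\C)$.
\end{prop}
\begin{proof}
As before, we may suppose that $s\ge100$ and, by merging, that the sizes lie between $s$ and $3s$. Let $X'$ be a symplectic space of dimension $6s$, with matrix $J'$. Each $\eta_i$ is the Wall form of a class of $\Sp(X')$ of support at least $s$. If $K_2$ is large, then by Proposition \ref{bounded} the first half of these classes has product $\Sp(X')$, and so has the second half. Since $\Sp(X')$ has an irreducible subgroup with two generators, we can choose elements $g_i=\Norm(\xi_i,\eta_i)$ that generate an irreducible group. Here each $\xi_i$ is a frame, and by irreducibility $\xi=(\xi_1,\dots,\xi_t)$ is surjective.

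Let $\mathcal T$ be the affine space of block upper triangular matrices with diagonal blocks $\eta_i$. Let $\eta\in\mathcal T$ have blocks $\xi_i^*J'\xi_j$ for $i<j$, so that $\eta-\eta^*=\xi^*J'\xi$. It suffices to show that the map
\[
\GL_k\times\mathcal T\to\GL_k,\qquad(a,\eta')\mapsto a^*\eta'a,
\]
has surjective differential at $(1,\eta)$.

Suppose that the functional $\tr(B\,\cdot\,)$ kills the image of the differential. Varying $\eta'$ shows that $B$ is block upper triangular. Varying $a$ gives $B\eta+B^*\eta^*=0$. So $b=B\eta$ is block upper triangular and satisfies $b^*\eta+\eta b=0$. Then $b^*=-\eta b\eta^{-1}$ is also block upper triangular, and hence $b=\diag(b_1,\dots,b_t)$.

For $\tau\in\C$, the matrix $e^{\tau b}$ preserves $\eta$. So it preserves the form $\xi^*J'\xi$, whose radical is $\ker\xi$. It therefore descends to an element $c_\tau\in\Sp(X')$, with $c_\tau\xi_i=\xi_ie^{\tau b_i}$. As $e^{\tau b_i}$ preserves $\eta_i$, equation (\ref{equiv}) shows that $c_\tau$ commutes with each $g_i$. By Schur's lemma and continuity, $c_\tau=1$. Each $\xi_i$ is injective, so $b=0$ and $B=0$.
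\end{proof}

\subsection{Irreducible triples}

\begin{lemma}\label{triple}
Let $n\ge10$, and let $k_1,k_2,k_3$ be integers between $0.6n$ and $0.8n$ with $k_1+k_2+k_3\ge2n$. Suppose that $k_1$ and $k_2$ are even, and that $k_3$ is even in the orthogonal case. Then there are $h_1,h_2,h_3\in H$ of ranks $k_1,k_2,k_3$ that have product $1$ and generate an irreducible group.
\end{lemma}
\begin{proof}
Put $m=k_1+k_2-n$ and $c=k_1+k_2+k_3-2n$, so that $0\le c\le m$. Choose an orthogonal decomposition $X=I\oplus A_1\oplus A_2$ into nondegenerate subspaces, with $\dim I=m$ and $\dim A_j=k_j-m$. Put $Y_j=I\oplus A_j$. By Proposition \ref{wall}, the elements of $H_{Y_j}$ of rank $k_j$ correspond to the nondegenerate members of an affine space $\mathcal A_j$ of bilinear forms on $Y_j$. This space is a coset of $\Lambda_{k_j}$.

Fix a form $z\in\Lambda_m$ on $I$ of rank $c$. This is possible because $c$ is even in the orthogonal case. The pairs $(\eta_1,\eta_2)\in\mathcal A_1\times\mathcal A_2$ with $(\eta_1-\eta_2)|_I=z$ form an affine space that projects onto both factors. Let $g_1,g_2$ be the elements given by a general such pair. Since $k_j$ is even, $g_j$ has $k_j$ distinct eigenvalues on $Y_j$. None of them is $1$, and no eigenvector lies in $I$.

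Now conjugate $g_2$ by a general element of $\Omega_{I^\perp}$, and move $Y_2$ and $\eta_2$ accordingly. We still have $Y_1\cap Y_2=I$, $Y_1+Y_2=X$ and $(\eta_1-\eta_2)|_I=z$. The group $\Omega_{I^\perp}$ is connected and acts irreducibly on $I^\perp$. So we may suppose that no eigenvector of $g_1$ in $Y_1$ is orthogonal to an eigenvector of $g_2$ in $Y_2$.

Let $X_0\ne0$ be a subspace stable under $g_1$ and $g_2$. As $Y_1^\perp\cap Y_2^\perp=0$, one of the two, say $g_1$, acts nontrivially on $X_0$. So $X_0$ contains an eigenvector $v\in Y_1$ of $g_1$. The spectral projector of $g_2$ onto an eigenline in $Y_2$ is given by pairing with the dual eigenvector, so it does not kill $v$. Hence $Y_2\subseteq X_0$, and in the same way $Y_1\subseteq X_0$. Thus $g_1$ and $g_2$ generate an irreducible group.

Next, $g_1v=g_2v$ if and only if $(1-g_1)v$ and $(1-g_2)v$ are the same vector $i\in I$. By the definition of the Norm, $(1-g_j)v=i$ means that $\la y,v\ra=\eta_j(y,i)$ for all $y\in Y_j$. Given $i$, these two conditions have a common solution $v$ exactly when $z(\cdot,i)=0$, and the solution is then unique. So $g_2^{-1}g_1$ has rank $n-(m-c)=k_3$. Take $h_1=g_1^{-1}$, $h_2=g_2$ and $h_3=g_2^{-1}g_1$.
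\end{proof}

\subsection{Proof of Theorem \ref{DS}}
Scott's inequality \cite{Scott} says that matrices $g_i$ which have product $1$ and generate a nontrivial irreducible group on $\C^n$ satisfy $\sum\rank(g_i-1)\ge2n$. In the orthogonal case $\det g=(-1)^{\rk g}$. So the conditions are necessary.

Suppose that they hold. Put $s=\max s_i$, and take $K=100\max(K_1,K_2)$. The order of the classes is immaterial, since the move $(g,g')\mapsto(gg'g^{-1},g)$ preserves the product and the group generated. By pairing the classes of odd rank, we can arrange all but at most one of the classes into packets of even total rank at most $2s$.

If $k>2.2n$, remove packets until the remaining total first lies between $2n$ and $2.1n$. The classes removed have even total rank at least $n/10\ge K_1s$. By Theorem \ref{main} their product contains $1$. So we may suppose that $2n\le k\le2.2n$.

Using the packets, divide the classes into three families whose total ranks $k_1,k_2,k_3$ satisfy the hypotheses of Lemma \ref{triple}. Let $h_1,h_2,h_3$ be as in that lemma. By Propositions \ref{dense}, \ref{product} and \ref{wall}, there are dense open sets $\mathcal U_j\subseteq\GL_{k_j}(\C)$ with the following property: if $\xi$ is a frame and $\eta\in\mathcal U_j$, then $\Norm(\xi,\eta)$ lies in the product of the $j$th family.

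The variety $N_{k_j}$ is an affine space. Its projection to $\eta$ is dominant, because a general symmetric or alternating form of size $k_j<n$ is induced from $X$. So the pairs with $\xi$ a frame and $\eta\in\mathcal U_j$ are dense in $N_{k_j}$, in the analytic topology. Hence there are elements $h_j'$, as close to $h_j$ as we like, with $h_j'$ in the product of the $j$th family.

We finish with the standard deformation argument (see \cite{Simpson,Kostov}). Consider the map
\[
(x_1,x_2,x_3)\mapsto x_1h_1x_1^{-1}\cdot x_2h_2x_2^{-1}\cdot x_3h_3x_3^{-1}
\]
from $H^3$ to $H$. The image of its differential at the identity is
\[
\sum_{j}\Ad(h_1\cdots h_{j-1})(1-\Ad h_j)\,\mathfrak h ,
\]
where $\mathfrak h$ is the Lie algebra of $H$. The orthogonal complement of this space under the trace form is the centralizer of $h_1,h_2,h_3$ in $\mathfrak h$, which is zero by irreducibility. By the implicit function theorem, once the $h_j'$ are close enough to the $h_j$, they have conjugates $h_j''$ close to $h_j$ with $h_1''h_2''h_3''=1$. Irreducibility is an open condition, so the $h_j''$ generate an irreducible group. Writing each $h_j''$ as a product of elements from the classes of its family gives the required solution. \qed

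\end{document}
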